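\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}
\usepackage[a4paper,margin=1.1in]{geometry}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{1em}{}[.]
\titleformat{\subsubsection}[runin]{\itshape}{\thesubsubsection}{1em}{}[.]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\sou}{\mathbf{s}}
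\newcommand{\tar}{\mathbf{t}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Bis}{Bis}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tHam}{\widetilde{\Ham}}

\title{Commutators of Hamiltonian diffeomorphisms\\ of Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using Lagrangian bisections of a linearized local symplectic groupoid, we extend Banyaga's theorem on commutators of Hamiltonian diffeomorphisms to all Poisson manifolds. The commutator subgroup is the kernel of a Calabi homomorphism with values in a quotient of the zeroth Poisson homology. Nothing is assumed about the rank, the singularities or the integrability of the Poisson structure. As applications, we treat symplectic foliations, Poisson surfaces and duals of compact Lie algebras.
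\end{abstract}
\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Let $(M,\pi)$ be a Poisson manifold, with bracket $\{u,v\}=\pi(du,dv)$ and Hamiltonian vector fields $X_H=\{H,\cdot\}$. The time-1 flows of compactly supported time-dependent Hamiltonians form a group $\Ham_c(M,\pi)$. Its infinitesimal counterpart is the Lie algebra $C^\infty_c(M)$, whose abelianization is the \textit{zeroth Poisson homology} with compact supports \cite{Brylinski},
\[
\HP^c_0(M,\pi)=C^\infty_c(M)\big/\{C^\infty_c(M),C^\infty_c(M)\}.
\]
The denominator is the linear span of the brackets, and no closure is taken. This paper is about the abelianization of the group.

\subsection*{The commutator subgroup}
Building on the work of Herman \cite{Herman} and Thurston \cite{Thurston}, Banyaga \cite{Banyaga} proved that the Hamiltonian group of a closed connected symplectic manifold is perfect. For an open one, he showed that the commutator subgroup is the kernel of the Calabi homomorphism.

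\begin{question}\label{q:main}
Which Hamiltonian diffeomorphisms of a Poisson manifold are products of commutators? In particular, when is $\Ham_c(M,\pi)$ perfect?
\end{question}

Rybicki proved perfectness for the leaf preserving diffeomorphisms of a regular foliation \cite{Rybicki95}, and began to extend Banyaga's theory to Poisson structures of constant rank \cite{Rybicki01}. Further intransitive groups are studied in \cite{HallerRybicki, MichalikRybicki}. The second of these papers discusses the Hamiltonian groups of Jacobi and Poisson manifolds, and obtains results on the structure of commutator subgroups without identifying them. On the infinitesimal side, Mart\'inez Torres and Miranda \cite{MTM} identified the zeroth homology of a Poisson manifold of constant rank with its top foliated cohomology.

The closest result to ours is due to Edtmair \cite{Edtmair}. He refined Banyaga's theorem by making the commutators depend smoothly on the diffeomorphism, and he allowed the symplectic manifold to have a boundary. Smooth dependence on parameters is well suited to families of symplectic manifolds, but it does not describe what happens where the rank of $\pi$ drops. Near a zero of $\pi$, there is in general no normal form and no torus on which Herman's theorem could be used, and the zero cannot be displaced. To our knowledge, no answer to Question \ref{q:main} has appeared, even for general structures of constant rank.

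\subsection*{The Calabi homomorphism}
Let $\tHam_c(M,\pi)$ be the group of homotopy classes $[H]$ of time-dependent Hamiltonians (Section \ref{sec:families}). It surjects onto $\Ham_c(M,\pi)$, and it carries a homomorphism
\[
\Cal:\tHam_c(M,\pi)\to \HP_0^c(M,\pi),\qquad [H]\mapsto \int_0^1H_t\,dt .
\]
Our main result says that there are no other abelian invariants.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intromain}
For every Poisson manifold $(M,\pi)$, the Calabi homomorphism induces an isomorphism from the abelianization of $\tHam_c(M,\pi)$ onto $\HP^c_0(M,\pi)$.
\end{theorem}

Let $\Lambda\subset\HP_0^c(M,\pi)$ be the group of Calabi invariants of the Hamiltonians whose time-1 flow is the identity. Question \ref{q:main} has the following answer.

\begin{theorem}[Corollaries \ref{cor:ham} and \ref{cor:normal}]
An element of $\Ham_c(M,\pi)$ is a product of commutators if and only if it is generated by a Hamiltonian $H$ for which $\int_0^1H_t\,dt$ is a sum of Poisson brackets. The abelianization of $\Ham_c(M,\pi)$ is $\HP_0^c(M,\pi)/\Lambda$.

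If $\pi$ vanishes nowhere, then the kernel of $\Ham_c(M,\pi)\to\HP_0^c(M,\pi)/\Lambda$ is perfect, and it is the smallest normal subgroup without a common fixed point.
\end{theorem}

As in the symplectic case, we do not compute $\Lambda$ in general. We also make no claim about the number of commutators.

\subsection*{Lagrangian bisections}
Our starting point is the approach of Smilde \cite{Smilde}, which builds on \cite{Xu, RybickiLag}. Poisson diffeomorphisms are replaced by coisotropic bisections of a Poisson groupoid, and a linearization of the groupoid around its units turns these into a linear space. In \cite{Smilde} this produces Lie group structures. We apply it to the local symplectic groupoid, which always exists, to obtain linear coordinates for the unknowns $a_i$ in the equation
\[
\varphi=[a_1,g_1]\cdots[a_m,g_m].
\]
Here the $g_i$ are fixed Hamiltonian flows, as in the work of Haller, Rybicki and Teichmann \cite{HRT} on $\operatorname{Diff}(M)$.

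The span of the brackets need not be closed, so it is not a suitable target for an implicit function theorem. We therefore lift the linearized equation to one-forms. It is then solved in two steps.
\begin{itemize}[noitemsep, topsep=0.3em, leftmargin=2cm]
\item[Step 1.] Solve the equation up to an error that vanishes to infinite order in $|\pi|$ (Section \ref{sec:formal}). Resonances are avoided by using each flow at the two times $1$ and $\sqrt2$, a device familiar from deconvolution \cite{BTY}.
\item[Step 2.] Remove the error by a Nash--Moser iteration on generating functions of Lagrangian bisections (Section \ref{sec:flat}). Now each $g_i$ consists of Diophantine rotations in small balls that accumulate at the zeros of $\pi$.
\end{itemize}
Diophantine rotations were introduced into the subject by Herman \cite{Herman}. The division into a formal and a flat problem has precedents in \cite{Sergeraert, MarcutZeiser}. We do not use the theorems of Herman, Banyaga or Edtmair.

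\subsection*{Applications}
The homology groups in the following examples are computed in Proposition \ref{prop:examples}.

\begin{example}[Symplectic foliations]
Let $\pi$ have constant rank $2n>0$, with symplectic foliation $\FF$. The abelianization of $\tHam_c(M,\pi)$ is the foliated cohomology group $H^{2n}_c(\FF)$. If this group vanishes, then $\Ham_c(M,\pi)$ is perfect. For a connected symplectic manifold it is $\RR$, and we recover Banyaga's description of the commutator subgroup.
\end{example}

\begin{example}[Log-symplectic surfaces]
Let $M$ be a closed, connected, oriented surface, and let $\pi=\omega^{-1}$ vanish transversally along a curve $Z$. The abelianization of $\tHam_c(M,\pi)$ is an extension of $C^\infty(Z)$ by $\RR$. The commutator subgroup of $\Ham_c(M,\pi)$ consists of the time-1 flows of the Hamiltonians whose time average $\overline H$ satisfies $\overline H|_Z=0$ and $\int_M\overline H\omega=0$.
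\end{example}

\begin{example}[Duals of compact Lie algebras]
Let $\mathfrak g$ be the Lie algebra of a compact Lie group. Then $\Ham_c(\mathfrak g^*)$ is perfect, while the abelianization of $\tHam_c(\mathfrak g^*)$ is the space of compactly supported Casimir functions.
\end{example}

\section{Poisson geometry: Hamiltonians and bisections}

Manifolds are Hausdorff, second countable and without boundary. All families are smooth. Families of Hamiltonians, and the families of one-forms to which the operator $\delta$ below is applied, are supported in one compact subset of $M$. A \textit{path} is a family parametrized by $t\in[0,1]$. We write $[a,b]=aba^{-1}b^{-1}$ and $\varphi_*=(\varphi^{-1})^*$.

\subsection{Hamiltonian families}\label{sec:families}
A Hamiltonian flow does not determine its Hamiltonian, so we keep track of both.

\begin{definition}
A \textit{Hamiltonian family} over a cube $Q$ is a family $\varphi$ of Poisson diffeomorphisms parametrized by $Q$, together with a one-form $\Theta$ on $Q$ with values in $C_c^\infty(M)$, subject to the following condition. If $s,t$ are coordinates on $Q$, and $H=\Theta(\del_t)$, $G=\Theta(\del_s)$, then
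\begin{equation}\label{eq:MC}
\del_t\varphi=X_H\circ\varphi,\qquad \del_sH-\del_tG=\{H,G\}.
\end{equation}
\end{definition}

The second equation is the integrability condition for the first, so it determines $\varphi$ from its value at one point. Using $\del_t(\varphi^*u)=\varphi^*(\del_tu+\{H,u\})$, one checks that the Hamiltonian families over $Q$ form a group, with
\begin{equation}\label{eq:product}
(\varphi,\Theta)(\varphi',\Theta')=(\varphi\varphi',\Theta+\varphi_*\Theta'),\qquad(\varphi,\Theta)^{-1}=(\varphi^{-1},-\varphi^*\Theta).
\end{equation}
A single Poisson diffeomorphism $g$ is regarded as the constant family $(g,0)$.

An \textit{isotopy} is a Hamiltonian family over $[0,1]$ with $\varphi_0=\id$. It is the same thing as a path of Hamiltonians $H$. Two such paths are \textit{homotopic} if they are the values of $H$ at $s=0$ and $s=1$ in a solution of \eqref{eq:MC} on $[0,1]^2$ with $G=0$ at $t=0,1$. The product \eqref{eq:product} respects homotopy. The homotopy classes therefore form a group
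\[
\HH=\tHam_c(M,\pi),
\]
which surjects onto $\Ham_c(M,\pi)$ via $[H]\mapsto\varphi_1$.

\begin{lemma}\label{lem:concat}
The product $[H][H']$ is represented by the concatenation of $H'$ and $H$, and $[H][H'][H]^{-1}=[\varphi_{1*}H']$, where $\varphi$ is the flow of $H$.
\end{lemma}
\begin{proof}
A curve in $Q$ pulls $\Theta$ back to a path of Hamiltonians, and curves with the same endpoints give homotopic paths. Apply this to the family $\varphi_t\varphi'_s$, comparing the diagonal of the square with the two routes along its boundary.
\end{proof}

In particular, $[H]$ is the product of the classes of the paths $\frac1NH_{(j+t)/N}$, for $0\le j<N$. We refer to this as \textit{subdividing time}.

\subsection{The Calabi homomorphism}
Define $\delta:\Omega^1_c(M)\to C_c^\infty(M)$ by $\delta\beta=-\pi(d\beta)$, so that
\[
\delta(u\,dv)=\{v,u\}.
\]
Up to sign, this is the differential of Poisson homology. Its image is the span of the brackets. It kills exact forms and commutes with Poisson diffeomorphisms, and hence $\delta\LL_{X_H}\beta=\{H,\delta\beta\}$.

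\begin{lemma}\label{lem:calabi}
The map $\Cal:\HH\to\HP_0^c(M,\pi)$ is a well-defined surjective homomorphism. Its kernel consists of the classes $[\delta\beta]$, where $\beta$ is a path of one-forms.
\end{lemma}
\begin{proof}
A homotopy changes $\overline H=\int_0^1H_t\,dt$ by $\iint\{H,G\}=\delta\iint G\,dH$. The integral is additive under concatenation, and constant paths give surjectivity. Clearly $\Cal[\delta\beta]=0$.

Conversely, suppose that $\overline H=\delta\overline\beta$. Put $G_t=t\overline H-\int_0^tH_{t'}\,dt'$, which vanishes at $t=0,1$. Let $H_{s,t}$ solve the linear transport equation $\del_sH=\del_tG+\{H,G\}$ with $H_{0,t}=H_t$. This is a homotopy, and
\[
H_{1,t}=\overline H+\int_0^1\{H_{s,t},G_t\}\,ds=\delta\Big(\overline\beta+\int_0^1G_t\,dH_{s,t}\,ds\Big).\qedhere
\]
\end{proof}

\subsection{Lagrangian bisections and generating functions}
Every Poisson manifold is the unit space of a local symplectic groupoid \cite{CDW, Karasev}. The units are Lagrangian, so the groupoid can be linearized around them \cite{Weinstein}. This gives a neighbourhood $O$ of the zero section in $T^*M$ and maps $\sou,\tar:O\to M$ with the following properties:
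\begin{itemize}[noitemsep, topsep=0.3em]
\item both maps are the identity on the zero section;
\item $\tar$ is a Poisson map for the bracket $\{h,k\}=\del_xh\cdot\del_pk-\del_ph\cdot\del_xk$;
\item $\{\sou^*u,\tar^*v\}=0$ for all $u,v\in C^\infty(M)$.
\end{itemize}
Fix a compact set $K\subset M$. If $S$ is supported in $K$ and is $C^2$-small, then the graph of $dS$ is a Lagrangian bisection: $\sou\circ dS$ and $\tar\circ dS$ are diffeomorphisms of $M$. We put
\[
l_S=(\tar\circ dS)\circ(\sou\circ dS)^{-1},\qquad \theta_S(V)=V\circ(\tar\circ dS)^{-1}.
\]
The next lemma is the Hamilton--Jacobi theory of the groupoid (cf.\ \cite{Cosserat}).

\begin{lemma}\label{lem:chart}
Let $S$ be a family of $C^2$-small functions supported in $K$. Then $l_S$, with $\Theta(\del_t)=\theta_S(\del_tS)$, is a Hamiltonian family. Moreover,
\begin{equation}\label{eq:left}
l_S^*\,\theta_S(V)=V\circ(\sou\circ dS)^{-1}.
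\end{equation}
\end{lemma}
\begin{proof}
Let $h=\tar^*\theta_S(\del_tS)$ and $k=\tar^*\theta_S(\del_sS)$. Then $\del_tS=h(x,\del_xS)$ and $\del_sS=k(x,\del_xS)$. By the first equation, the flow of $X_h$ carries the graphs of $dS$ into each other. This flow preserves the fibres of $\sou$ and projects under $\tar$ to the flow of $\theta_S(\del_tS)$. This proves the first equation in \eqref{eq:MC}. Applied to the path $tS$, it also shows that $l_S$ is a Poisson map.

Next we equate the mixed derivatives of $S$. The terms containing the Hessian of $S$ cancel, and we obtain $\del_sh-\del_tk=\{h,k\}$ on the graph of $dS$. Since $\tar$ is Poisson and maps the graph onto $M$, this is the second equation in \eqref{eq:MC}. Formula \eqref{eq:left} follows from the definitions.
\end{proof}

The point of this chart is that \eqref{eq:left} is invertible in $V$, by an explicit formula.

\subsection{Products of commutators}\label{sec:commutators}
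Let $F_1,\dots,F_m\in C_c^\infty(M)$, let $g_i^s$ be the flow of $F_i$, and put
\[
g_i=g_i^1,\qquad A_iu=\int_0^1g^s_{i*}u\,ds.
\]
Given Hamiltonian families $(a_i,\Theta_i)$, we set $v_i=a_i^*\Theta_i$ and
\[
P=[a_1,g_1]\cdots[a_m,g_m],\qquad b_i=[a_1,g_1]\cdots[a_{i-1},g_{i-1}]\,a_i,
\]
\begin{equation}\label{eq:Gamma}
\Gamma=\sum_{i=1}^m b_{i*}\big((A_iv_i)\,dF_i\big).
\end{equation}

\begin{lemma}\label{lem:commutators}
The one-form of the Hamiltonian family $P$ is $\delta\Gamma$. If the $a_i$ are isotopies, then $[\delta\Gamma]\in[\HH,\HH]$, and for every path of one-forms $\beta$,
\[
[\delta\beta]=[\delta\Gamma]\,\big[\delta P^*(\beta-\Gamma)\big].
\]
\end{lemma}
\begin{proof}
By \eqref{eq:product}, the one-form of $[a_i,g_i]$ is $a_{i*}(v_i-g_{i*}v_i)$. Moreover,
\[
v_i-g_{i*}v_i=\int_0^1\{F_i,g_{i*}^sv_i\}\,ds=\delta\big((A_iv_i)\,dF_i\big).
\]
The first and last statements now follow from \eqref{eq:product}. By Lemma \ref{lem:concat}, the class of the isotopy $[a_i,g_i]$ is the commutator of the class of $a_i$ with $[F_i]$.
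\end{proof}

For isotopies, the paths $v=(v_1,\dots,v_m)$ can be prescribed freely: $a_i^{-1}$ is the isotopy with Hamiltonian $-v_i$. In that case we write $\Gamma=\Gamma(v)$.

\section{Commutators along the zero set}\label{sec:formal}

In this section, we reduce the main theorem to one-forms that vanish to infinite order in $|\pi|$.

\subsection{The filtration}
Fix an embedding $(x^a)$ of $M$ in a Euclidean space. The forms $dx^a$ generate $\Omega^1(M)$. Let $I$ be the ideal generated by the finitely many functions $u^{ab}=\{x^a,x^b\}$. A family of functions is said to lie in $I^k$ if it is a combination of monomials of degree $k$ in the $u^{ab}$, with smooth families as coefficients. We define $I^k\Omega^1$ in the same way, and put $I^\infty\Omega^1=\bigcap_kI^k\Omega^1$.

All brackets lie in $I$. It follows that $I^k$ and $I^k\Omega^1$ are preserved by families of Poisson diffeomorphisms and by the operators $\LL_{X_H}$. They are also preserved by integration over parameters. By the Leibniz rule, if $H\in I^k$ and $j,k\geq1$, then $\LL_{X_H}$ maps $I^j\Omega^1$ into $I^{j+k-1}\Omega^1$. The flow $\varphi$ of $H$ satisfies $\varphi_{t*}\eta-\eta=-\int_0^t\LL_{X_H}\varphi_*\eta$, and so
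\begin{equation}\label{eq:gain}
(\varphi_*-1)\,I^j\Omega^1\subset I^{j+k-1}\Omega^1\qquad (H\in I^k,\ j,k\ge1).
\end{equation}
For $0\le k\le\infty$, let
\[
\HH_k=\big\{[\delta\beta]:\ \beta\text{ is a path in }I^k\Omega^1\big\}.
\]
These are subgroups by \eqref{eq:product}, and $\HH_0=\ker\Cal$ by Lemma \ref{lem:calabi}. By Lemma \ref{lem:commutators},
\begin{equation}\label{eq:reduce}
\beta-\Gamma(v)\in I^k\Omega^1\quad\Longrightarrow\quad[\delta\beta]\in[\HH,\HH]\,\HH_k.
\end{equation}
The same conclusion holds if $\beta-\Gamma(v)$ lies in $I^k\Omega^1$ up to a path of exact forms.

\begin{proposition}\label{prop:formal}
We have $\HH_0\subset[\HH,\HH]\,\HH_\infty$.
\end{proposition}

This is the combination of Lemmas \ref{lem:order0}, \ref{lem:order1} and \ref{lem:order2} below. In each of them, $K$ is a compact neighbourhood of the support of the given path $\beta$, and $f^a\in C_c^\infty(M)$ agrees with $x^a$ near $K$.

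\subsection{The first two orders}

\begin{lemma}\label{lem:order0}
We have $\HH_0\subset[\HH,\HH]\,\HH_1$.
\end{lemma}
\begin{proof}
Take $F_a=f^a$ and write $\beta=\sum v_a\,dF_a$, with $v_a$ supported in $K$. Then $A_av_a-v_a\in I$. By Cartan's formula, $\LL_{X_H}\eta$ lies in $I\Omega^1$ up to an exact form, for all $H$ and $\eta$. After integration, the same is true of $b_{a*}\eta-\eta$. Hence $\beta-\Gamma(v)$ lies in $I\Omega^1$ up to a path of exact forms.
\end{proof}

At the next order, the equation becomes an ordinary differential equation at each point of $M$.

\begin{lemma}\label{lem:order1}
We have $\HH_1\subset[\HH,\HH]\,\HH_2$.
\end{lemma}
\begin{proof}
List the generators $u^{bc}dx^a$ of $I\Omega^1$ as $\eta_\nu=u_\nu\,dx^{a(\nu)}$, for $1\le\nu\le m$. For an $\RR^m$-valued function $z$, write $z\cdot\eta=\sum z^\nu\eta_\nu$. Let $\equiv$ denote congruence modulo $I^2\Omega^1$. Choose smooth matrix functions $C_\nu,D_\nu$ on $M$ that express $\LL_{X_{u_\nu}}\eta_\mu$ and $\LL_{X_{f^{a(\nu)}}}\eta_\mu$ in terms of the generators. For all functions $y$ and $z$,
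\begin{equation}\label{eq:pointwise}
\LL_{X_{yu_\nu}}(z\cdot\eta)\equiv(yC_\nu z)\cdot\eta,\qquad \LL_{X_{f^{a(\nu)}}}(z\cdot\eta)\equiv(D_\nu z)\cdot\eta.
\end{equation}
Indeed, derivatives of $z$ along Hamiltonian vector fields lie in $I$, and in
\[
\LL_{X_{yu}}\eta_\mu=y\,\LL_{X_u}\eta_\mu+\eta_\mu(X_u)\,dy+u\,\LL_{X_y}\eta_\mu+\eta_\mu(X_y)\,du
\]
the last three terms lie in $I^2\Omega^1$ when $u\in I$.

Take $F_\nu=\epsilon f^{a(\nu)}$ and $v_\nu=\dot Y^\nu u_\nu$, where $Y$ is a path of $\RR^m$-valued functions supported in $K$, with $Y_0=0$. By \eqref{eq:pointwise}, the path $\zeta=(e^{Y^\nu C_\nu}z)\cdot\eta$ satisfies
\[
\del_t(a_{\nu*}\zeta)=a_{\nu*}\big(\dot\zeta-\LL_{X_{v_\nu}}\zeta\big)\equiv0
\]
for time-independent $z$. The same argument applies to $g_\nu^s$. Hence, for every family $z$,
\[
a_{\nu*}(z\cdot\eta)\equiv(e^{-Y^\nu C_\nu}z)\cdot\eta,\qquad g^s_{\nu*}(z\cdot\eta)\equiv(e^{-s\epsilon D_\nu}z)\cdot\eta.
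\]
Consequently, $b_{\nu*}$ is represented by a product $B_\nu(x,Y)$ of such exponentials, and $B_\nu(x,0)=1$.

Since $g_\nu^s$ preserves $F_\nu$, we have $(A_\nu v_\nu)\,dF_\nu=\epsilon\int_0^1g^s_{\nu*}(\dot Y^\nu\eta_\nu)\,ds$. Therefore
\[
\Gamma(v)\equiv\epsilon\,\big(E(x,Y)\dot Y\big)\cdot\eta,
\]
where the $\nu$-th column of the matrix $E(x,Y)$ is that of $B_\nu(x,Y)\int_0^1e^{-s\epsilon D_\nu(x)}ds$. Fix $\epsilon>0$ so small that $E(x,0)$ is invertible for $x\in K$. Then $E(x,Y)$ is invertible for $x$ near $K$ and $Y$ near $0$.

Write $\beta=z\cdot\eta$, with $z$ supported in $K$. After subdividing time, $z$ is as small as we like. The equation $\epsilon\dot Y=E(x,Y)^{-1}z_t(x)$, with $Y_0=0$, then has a solution on $[0,1]$. It is smooth in $(t,x)$ and supported in $K$. For this solution $\Gamma(v)\equiv\beta$, and \eqref{eq:reduce} applies.
\end{proof}

\subsection{The higher orders}
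All remaining orders must be treated with one finite set of commutators. We let $(F_i)$ be the list of the functions $f^a$ and $\sqrt2f^a$, and put
\[
\Gamma_0(h)=\sum_i(A_ih_i)\,dF_i.
\]

\begin{lemma}\label{lem:deconvolution}
Let $k\geq1$, and let $\eta$ be a path in $I^k\Omega^1$ supported in the interior of $K$. There are paths $h_i\in I^k$, supported in any given neighbourhood of $\supp\eta$, with $\Gamma_0(h)-\eta\in I^{k+1}\Omega^1$.
\end{lemma}
\begin{proof}
Let $\mu$ be the list of monomials of degree $k$. By linearity, we may assume that $\eta=(z\cdot\mu)\,df$, where $f=f^a$ and $z$ is supported in the given neighbourhood. Choose a matrix function $D$ expressing the brackets $\{f,\mu_j\}$ in terms of $\mu$. As in the previous proof, push-forward by the time-$s$ flow of $f$ sends $c\cdot\mu$ to $(e^{-sD}c)\cdot\mu$, modulo $I^{k+1}$. Assign $c\cdot\mu$ to $f$ and $c'\cdot\mu$ to $\sqrt2f$, and let the other $h_i$ be zero. Modulo $I^{k+1}\Omega^1$, we find
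\[
\Gamma_0(h)\equiv\big((J_1(D)c+J_{\sqrt2}(D)c')\cdot\mu\big)\,df,\qquad J_\lambda(\zeta)=\int_0^\lambda e^{-s\zeta}ds=\frac{1-e^{-\lambda\zeta}}{\zeta}.
\]
The entire functions $J_1$ and $J_{\sqrt2}$ have simple zeros, and none in common. Choose an entire function $p$ that equals $1/J_1$ at the zeros of $J_{\sqrt2}$. Then $p'=(1-pJ_1)/J_{\sqrt2}$ is entire, and $J_1p+J_{\sqrt2}p'=1$. Take $c=p(D)z$ and $c'=p'(D)z$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $v_i\in I^2$ and $h_i\in I^k$, with $k\ge2$. Then $\Gamma(v+h)-\Gamma(v)-\Gamma_0(h)\in I^{k+1}\Omega^1$.
\end{lemma}
\begin{proof}
Let $\mathcal N_k$ be the group of isotopies with Hamiltonian in $I^k$. It is normalized by the $g_i$. It is also normalized by every isotopy $a$. Indeed, let $a$ have Hamiltonian $G$, and let $\varphi$ have Hamiltonian $H\in I^k$. The Hamiltonian of $a\varphi a^{-1}$ is $a_*(H+(1-\varphi_*)a^*G)$, and $1-\varphi_*$ maps all functions into $I^k$.

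Denote by a prime the objects associated to $v+h$. Then $a_i,a_i'\in\mathcal N_2$. The isotopy $a_i(a_i')^{-1}$ has Hamiltonian $-a_{i*}h_i$, so it lies in $\mathcal N_k$. Hence $b_i,b_i'\in\mathcal N_2$ and $b_i'b_i^{-1}\in\mathcal N_k$. The difference in the statement equals
\[
\sum_i(b'_{i*}-1)\big((A_ih_i)\,dF_i\big)+\sum_i(b'_{i*}-b_{i*})\big((A_iv_i)\,dF_i\big),
\]
and both sums lie in $I^{k+1}\Omega^1$ by \eqref{eq:gain}.
\end{proof}

\begin{lemma}\label{lem:order2}
We have $\HH_2\subset[\HH,\HH]\,\HH_\infty$.
\end{lemma}
\begin{proof}
Let $\beta\in I^2\Omega^1$. Choose compact sets $\supp\beta\subset K_2\subset K_3\subset\cdots\subset K$, each in the interior of the next. We construct paths $v^{(k)}\in I^2$, supported in $K_k$, with $\beta-\Gamma(v^{(k)})\in I^k\Omega^1$. We start from $v^{(2)}=0$.

Let $Z$ be the zero set of $\pi$, and $\varrho=\sum(u^{ab})^2$. Any family that vanishes near $Z$ is divisible by all powers of $\varrho$, and thus lies in all powers of $I$. Hamiltonian flows fix $Z$ pointwise, so the support of $\beta-\Gamma(v^{(k)})$ meets $Z$ only inside $K_k$. Up to $I^\infty\Omega^1$, we may therefore cut this form off to be supported in the interior of $K_{k+1}$. Lemma \ref{lem:deconvolution}, applied to the result, gives $h^{(k)}\in I^k$ supported in $K_{k+1}$. By Lemma \ref{lem:perturb}, we can take $v^{(k+1)}=v^{(k)}+h^{(k)}$.

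We sum these corrections by Borel's method. Let $\chi\in C^\infty_c(\RR)$ be equal to $1$ near $0$. On the support of $\chi(\varrho/\epsilon^2)$, the derivatives of order $j$ of this function are $O(\epsilon^{-j})$, and those of a family $c\in I^N$ are $O(\epsilon^{N-j})$. For compactly supported $c$, it follows that $\chi(\varrho/\epsilon^2)c\to0$ in $C^{N-1}$ as $\epsilon\to0$.

For each $k\le j/2$, expand $h^{(j)}$ in the monomials of degree $k$, with coefficients $c\in I^{j-k}$ supported in $K$. Choose $\epsilon_j$ so that, for all these finitely many coefficients, $\chi(\varrho/\epsilon_j^2)c$ has norm at most $2^{-j}$ in $C^{\lceil j/2\rceil-1}$. Then the series
\[
v=\sum_{j\ge2}\chi(\varrho/\epsilon_j^2)\,h^{(j)}
\]
converges smoothly, and the sum of the terms with $j\geq2k$ lies in $I^k$. The cut-offs change each term by a family that vanishes near $Z$, so $v-v^{(k)}\in I^k$ for all $k$. By Lemma \ref{lem:perturb}, $\beta-\Gamma(v)\in I^\infty\Omega^1$.
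\end{proof}

\section{Commutators of flat Hamiltonians}\label{sec:flat}

This section is devoted to the second step.

\begin{proposition}\label{prop:flat}
We have $\HH_\infty\subset[\HH,\HH]$.
\end{proposition}

We fix a path $\beta\in I^\infty\Omega^1$, a compact neighbourhood $K$ of its support, and a Riemannian metric on $M$.

\subsection{Weighted spaces}
Let $|\pi|$ be the operator norm of $\pi^\sharp$, and put
\[
w=\min\{1,\,|\pi|,\,\dist(\cdot,M\setminus K)\},\qquad W=\{w>0\}.
\]
The last entry is omitted if $K=M$. The function $w$ is Lipschitz. Every derivative of $\beta$ in $(t,x)$ is $O(w^N)$ for every $N$.

Let $r=\epsilon_0w^2$, with $\epsilon_0>0$ small. For $x\in W$, identify $T_xM$ isometrically with Euclidean space, whose unit ball is $B$, and consider the chart
\[
\kappa_x:B\to B_x\subset W,\qquad\kappa_x(\xi)=\exp_x(r(x)\xi).
\]
If $B_x$ meets $B_y$, then $w(y)/w(x)=1+O(\epsilon_0w(x))$. We call objects in these charts \textit{uniformly bounded} if each of their $C^n$-norms is bounded independently of $x$. The transition maps are uniformly bounded. Since $r\leq|\pi|$, so are the Poisson structures
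\[
\pi_x=\frac{r(x)^2}{|\pi(x)|}\,\kappa_x^*\pi,
\]
and $|\pi_x(0)|=1$.

\begin{lemma}\label{lem:weight}
There is a function $\sigma:W\to(0,1]$ with the following properties.
\begin{itemize}[noitemsep, topsep=0.3em]
\item[(i).] For every $N$, we have $\sigma=O(w^N)$.
\item[(ii).] There is a constant $C$ such that $\sigma(y)\le C\sigma(x)$ whenever $B_x$ meets $B_y$.
\item[(iii).] Every derivative of $\beta$ is $O(\sigma^N)$ for every $N$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\ell=-\log w$. Choose $0<\ell_1<\ell_2<\cdots$, with gaps at least $1$, such that the derivatives of $\beta$ of order at most $n$ are bounded by $w^{n^2}$ where $\ell\ge\ell_n$. Let $\nu$ be the piecewise linear function with $\nu(0)=0$ and $\nu(\ell_n)=n-1$, and set $\sigma=w^{\nu(\ell)}$.

Property (i) holds because $\nu\to\infty$. On $\{\ell_n\le\ell\le\ell_{n+1}\}$ we have $w^{n^2}\le\sigma^n$, which gives (iii). Finally, $|d\log\sigma/d\ell|\le2\ell$, and $\ell$ changes by $O(w)$ between intersecting balls. Since $\ell w$ is bounded, (ii) follows.
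\end{proof}

For a path $u$ of functions or one-forms on $W$, let $|u|_{n,x}$ be the $C^n$-norm of $\kappa_x^*u$ on $[0,1]\times B$, and put
\[
\|u\|_n=\sup_{x\in W}\sigma(x)^{-n}|u|_{n,x}.
\]
Let $\Sch^0$ and $\Sch^1$ be the Fr\'echet spaces of paths of functions and of one-forms for which all these norms are finite. By (iii), $\beta\in\Sch^1$. By (i), every fixed power of $r^{-1}$ is $O(\sigma^{-1})$. Hence elements of $\Sch^0$ and $\Sch^1$ extend by zero to smooth paths on $M$, supported in $K$, and $\|\cdot\|_2$ controls the ordinary $C^2$-norm.

\subsection{Local rotations}
We need enough periodic Hamiltonian flows to span the cotangent bundle. They exist at every point where $\pi\neq0$, whatever the transverse singularity is.

\begin{lemma}\label{lem:rotations}
There are $0<\rho<1/2$ and uniformly bounded functions $f_{x,a}\in C_c^\infty(B)$, for $x\in W$ and $1\le a\le\dim M$, with the following properties.
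\begin{itemize}[noitemsep, topsep=0.3em]
\item[(i).] The forms $df_{x,a}$ are a coframe on $\rho B$, with uniformly bounded dual frame.
\item[(ii).] Every orbit of the $\pi_x$-Hamiltonian flow of $f_{x,a}$ that meets $\rho B$ is $2\pi$-periodic.
\end{itemize}
\end{lemma}
\begin{proof}
Choose orthonormal linear coordinates $\xi_a$ with $|X_{\xi_1}(0)|=1$. Put $p_1=\xi_1$ and $p_a=\xi_1+\xi_a/2$ for $a>1$, so that $|X_{p_a}(0)|\ge1/2$. By the flow box theorem, there are uniformly bounded functions $q_a$, defined on a ball of fixed radius, with $q_a(0)=0$ and $\{p_a,q_a\}=1$. For a small constant $\epsilon>0$, put
\[
f_{x,a}=\chi\cdot\tfrac12\big((p_a+\epsilon)^2+q_a^2\big),
\]
where $\chi$ is a fixed cut-off function, supported in that ball and equal to $1$ near $0$.

Write $p=p_a+\epsilon$ and $q=q_a$. The vector fields $X_p$ and $X_q$ commute, and the Hamiltonian vector field of $f_{x,a}$ is $pX_p+qX_q$ where $\chi=1$. Let $(p(s),q(s))$ solve $\dot q=p$, $\dot p=-q$, with initial value $(p(\xi),q(\xi))$. The orbit of $\xi\in\rho B$ is then
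\[
s\mapsto\exp\big((q(s)-q(0))X_p-(p(s)-p(0))X_q\big)(\xi).
\]
This curve stays within distance $O(\epsilon+\rho)$ of $0$, so it remains in the region where $\chi=1$. It is $2\pi$-periodic. On $\rho B$ we have $df_{x,a}=\epsilon\,dp_a+O(\rho)$. It suffices to fix $\epsilon$ small, and then $\rho$ much smaller than $\epsilon$.
\end{proof}

Choose a maximal family of points $x_j\in W$ for which the sets $\kappa_{x_j}(\frac{\rho}{20}B)$ are disjoint. We abbreviate $\kappa_j,B_j,r_j,\sigma_j,f_{j,a}$ for the objects at $x_j$. The sets $\kappa_j(\frac\rho2B)$ cover $W$, and a comparison of volumes shows that each $B_j$ meets a bounded number of the others. We can therefore colour the indices $j$ with finitely many colours, so that balls $B_j$ of the same colour are disjoint.

Let $i=1,\dots,m$ run through the pairs consisting of a colour and an index $a$. Set
\[
F_i=\sum_{j\text{ of the colour of }i}N_j\,\kappa_{j*}f_{j,a},\qquad N_j=\frac{\alpha_jr_j^2}{|\pi(x_j)|},\qquad\alpha_j=\frac{2\pi\sqrt2}{\lceil1/\sigma_j\rceil}.
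\]
We have $N_j=O(\sigma_j)$ and $N_j^{-1}=O(\sigma_j^{-2})$. By Lemma \ref{lem:weight}(i), $F_i$ extends by zero to a smooth function on $M$, supported in $K$. In the chart $\kappa_j$, the flow $g_i^s$ is the time-$s\alpha_j$ flow of $f_{j,a}$ for $\pi_{x_j}$. In particular, the maps $g_i^s$ with $|s|\le1$ are uniformly bounded.

\begin{lemma}\label{lem:diophantine}
Let $j$ have the colour of $i$, and let $u$ be a path of functions supported in $\kappa_j(\rho B)$. The equation $A_iv=u$ has a solution supported in $B_j$, which is linear in $u$ and pointwise in $t$, with $|v|_{n,x_j}\le C_n|u|_{n+4,x_j}$. The constants do not depend on $j$.
\end{lemma}
\begin{proof}
We work in the chart $\kappa_j$, and let $\phi^s$ be the flow of $f_{j,a}$. By Lemma \ref{lem:rotations}, $u\circ\phi^s$ is $2\pi$-periodic in $s$ at every point. Its Fourier coefficients $u_k$ satisfy $u_k\circ\phi^s=e^{\mathrm iks}u_k$, and integration by parts gives $|u_k|_{n}\le C_n(1+|k|)^{-4}|u|_{n+4}$.

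The operator $A_i$ fixes $u_0$, and for $k\neq0$ it multiplies $u_k$ by $(1-e^{-\mathrm ik\alpha_j})/(\mathrm ik\alpha_j)$. With $m_j=\lceil1/\sigma_j\rceil$, we have
\[
|1-e^{-\mathrm ik\alpha_j}|\ge\frac{4}{m_j}\dist(k\sqrt2,\ZZ)\ge\frac{c}{m_j|k|}.
\]
So the multiplier has modulus at least $c'/k^2$, with $c'>0$ independent of $j$. Divide each $u_k$ by its multiplier and sum.
\end{proof}

\subsection{The linearized equation}
The unknown is $y\in(\Sch^0)^m$. Write $\hat y_t=\int_0^ty_{t'}\,dt'$. For small $y$, we use $S=\hat y$ as a list of generating functions, and apply Section \ref{sec:commutators} to the isotopies $a_i=l_{S_i}$. Define
\[
\gamma(S)h=\sum_ib_{i*}\Big(A_i\big(h_i\circ(\sou\circ dS_i)^{-1}\big)\,dF_i\Big).
\]
By Lemmas \ref{lem:chart} and \ref{lem:commutators}, the isotopy $P$ has Hamiltonian
\[
\Phi(y)=\delta\big(\gamma(\hat y)y\big),\qquad\text{and}\qquad[\Phi(y)]\in[\HH,\HH].
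\]
We have to solve $\Phi(y)=\delta\beta$.

The same lemmas apply to the two-parameter family $\hat y+s\hat h$, for which the $s$-component of the one-form of $P$ is $\delta(\gamma(\hat y+s\hat h)\hat h)$. Equation \eqref{eq:MC} therefore gives
\begin{equation}\label{eq:lift}
\del_s\Phi(y+sh)=\delta\big(T(y+sh)h\big),
\end{equation}
where
\[
T(y)h=(\del_t+\LL_{X_{\Phi(y)}})\big(\gamma(\hat y)\hat h\big)=P_*\,\del_t\,P^*\big(\gamma(\hat y)\hat h\big).
\]
Thus $T$ lifts the derivative of $\Phi$ to one-forms.

\begin{lemma}\label{lem:tame}
There are $\tau\geq1$ and $\epsilon>0$ such that, for $\|y\|_{2\tau}<\epsilon$, the operator $T(y):(\Sch^0)^m\to\Sch^1$ has a right inverse $R(y)$, and the estimates \eqref{eq:A1} and \eqref{eq:A2} of Appendix \ref{app} hold.
\end{lemma}
\begin{proof}
We first describe the diffeomorphisms involved, then construct $R$, and finally prove the estimates. Write $|u|^*_{n,x}$ for the supremum of $|u|_{n,x'}$ over the points $x'$ for which $B_{x'}$ is joined to $B_x$ by a chain of balls of some fixed length.

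\smallskip
\textit{The diffeomorphisms.} Let $\psi$ be one of the maps $\sou\circ dS_i$, $\tar\circ dS_i$. The source and target are the identity on the zero section. So, in the chart $\kappa_x$,
\[
\psi(\xi)=\xi+\Psi_x\big(\xi,\,r(x)^{-2}\del_\xi\kappa_x^*S_i\big),
\]
where $\Psi_x$ is uniformly bounded for bounded arguments, and $\Psi_x(\xi,0)=0$. Recall that $r^{-2}=O(\sigma^{-1})$. If $\|S\|_2$ is small, then $\psi$ is $C^1$-close to the identity in all charts, and $|\psi-\id|_{n,x}\le C_n\sigma(x)^{-1}|S|_{n+1,x}$.

We use the standard estimates for products, compositions and inverses on a ball \cite[Part II, Section 2]{Hamilton}:
\[
|uv|_n\le C_n(|u|_n|v|_0+|u|_0|v|_n),\qquad|u\circ\psi^{\pm1}|_n\le C_n(|u|_n+|u|_1|\psi-\id|_n).
\]
In the second one, $\psi$ is $C^1$-close to the identity, and the right side is taken on a slightly larger ball. For functions and for one-forms $u$, and $\|S\|_3$ small, they give
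\begin{equation}\label{eq:local}
|(\psi^{\pm1})^*u|_{n,x}\le C_n\big(|u|^*_{n,x}+\sigma(x)^{-1}|S|^*_{n+2,x}\,|u|^*_{1,x}\big).
\end{equation}
The maps $b_i$ and $P$ are finite composites of the $\psi^{\pm1}$ and the uniformly bounded maps $g_i^{\pm1}$. They equal the identity when $S=0$. Hence they too are $C^1$-close to the identity in all charts, and they satisfy \eqref{eq:local}.

\smallskip
\textit{The right inverse.} Fix $\vartheta\in C_c^\infty(\rho B)$, with $\vartheta\geq 0$ and $\vartheta=1$ on $\frac\rho2B$. Put
\[
\eta_i=\sum_{j\text{ of the colour of }i}\kappa_{j*}(\vartheta\,df_{j,a}).
\]
These forms are uniformly bounded. By Lemma \ref{lem:rotations}(i), they span $T^*W$, and the matrix $\sum_i\eta_i\otimes\eta_i$ is bounded below in the charts, independently of the chart. For small $S$, the same is true of the forms $b_{i*}\eta_i$.

Given $\zeta\in\Sch^1$, let $(\zeta_i)$ be the pointwise solution of $\sum\zeta_i\,b_{i*}\eta_i=\zeta$ of least Euclidean length. In each chart it is obtained by inverting the matrix $\sum_i b_{i*}\eta_i\otimes b_{i*}\eta_i$. Therefore
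\begin{equation}\label{eq:local2}
|\zeta_i|_{n,x}\le C_n\big(|\zeta|_{n,x}+\sigma(x)^{-1}|S|^*_{n+2,x}\,|\zeta|_{0,x}\big).
\end{equation}
On a ball $B_j$ of the colour of $i$, we have $\eta_i=N_j^{-1}(\kappa_{j*}\vartheta)\,dF_i$. On each such ball, we use Lemma \ref{lem:diophantine} to solve
\begin{equation}\label{eq:solve}
A_iv_i=N_j^{-1}(\kappa_{j*}\vartheta)\,b_i^*\zeta_i,
\end{equation}
and we put $v_i=0$ elsewhere. Then $\gamma^+(S)\zeta=(v_i\circ\sou\circ dS_i)_i$ satisfies $\gamma(S)\gamma^+(S)\zeta=\zeta$. This construction is pointwise in $t$. Define
\[
R(y)\zeta=\del_t\Big(\gamma^+(\hat y)\,P_*\int_0^tP^*\zeta\,dt'\Big).
\]
The expression in parentheses vanishes at $t=0$, so it is recovered by integrating $R(y)\zeta$. It follows that $T(y)R(y)\zeta=\zeta$.

\smallskip
\textit{The estimates.} The operators $T$ and $R$ are finite sums of finite composites of the following operations:
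\begin{itemize}[noitemsep, topsep=0.3em]
\item pull-back by the maps $\psi^{\pm1}$, and the map $\zeta\mapsto(\zeta_i)$;
\item $\del_t$, integration in $t$, $A_i$, pull-back by $g_i^{\pm1}$, multiplication by $dF_i$, and the map $b_i^*\zeta_i\mapsto v_i$ in \eqref{eq:solve}.
\end{itemize}
The operations of the first kind satisfy \eqref{eq:local} or \eqref{eq:local2}. Those of the second kind do not depend on $y$, and the $|\cdot|_{n,x}$-norm of their output is at most $C_n\sigma(x)^{-2}|u|^*_{n+4,x}$. Multiply these inequalities by $\sigma(x)^{-n}$, and use that $|u|^*_{n,x}\le C_n\sigma(x)^n\|u\|_n$ by Lemma \ref{lem:weight}(ii). We find that each operation satisfies \eqref{eq:A1} with $\tau=4$. Estimates of this form are preserved under sums and composites, with a larger $\tau$.

Finally, $T(y)$ depends on $y$ only through the pull-backs by $\psi^{\pm1}$. The derivative of $\psi^*u$ in a direction $h'$ is $\psi^*\LL_Yu$. Here $Y$ is the derivative of $\psi$, composed with $\psi^{-1}$, and it satisfies $|Y|_{n,x}\le C_n\sigma(x)^{-1}|h'|^*_{n+1,x}$ when $\|S\|_{n+2}\le1$. The same holds for $\psi^{-1}$. So there is a $\tau_0$, independent of $n$, such that
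\[
\|DT(y)(h',h)\|_n\le C_n\|h'\|_{n+\tau_0}\|h\|_{n+\tau_0}
\]
for small $y$ with $\|y\|_{n+\tau_0}\le1$. Take $\tau\ge\tau_0$ and $n=\tau$. This gives \eqref{eq:A2}.
\end{proof}

\subsection{Solving the equation}
It remains to construct smoothing operators on $\Sch^0$. Let $\Sigma^0_\lambda$, for $\lambda\geq1$, be the usual smoothing operators on $[0,1]\times B$, sending paths supported in $\frac12B$ to paths supported in $B$. They satisfy \eqref{eq:smoothing} for the $C^n$-norms. Normalize the functions $\kappa_{j*}\vartheta$ to a uniformly bounded partition of unity $\vartheta_j$, and put
\[
\Sigma_\lambda u=\sum_{j:\ \lambda\sigma_j\ge1}\kappa_{j*}\,\Sigma^0_{\lambda\sigma_j}\,\kappa_j^*(\vartheta_ju).
\]
These operators satisfy \eqref{eq:smoothing} for the norms $\|\cdot\|_n$. For the terms that are kept, this follows from
\[
\sigma_j^{-n-k}(\lambda\sigma_j)^k=\lambda^k\sigma_j^{-n},\qquad\sigma_j^{-n}(\lambda\sigma_j)^{-k}=\lambda^{-k}\sigma_j^{-n-k}.
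\]
For the terms that are omitted, we have $\sigma_j^{-n}\le\lambda^{-k}\sigma_j^{-n-k}$.

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Keep $\sigma$ and the $F_i$ fixed. After subdividing time, we may assume that $\|\beta\|_{23\tau+1}$ is as small as we like. By Lemma \ref{lem:tame}, Lemma \ref{lem:NM} applies. It yields a sequence $y_k\to y$ with $y_0=0$, and one-forms $\beta_k$ with $\|\beta_k\|_\tau\to0$. By \eqref{eq:lift} and $\Phi(0)=0$,
\[
\Phi(y_k)+\delta\beta_k=\delta\beta\qquad\text{for all }k.
\]
In the limit, $\Phi(y)=\delta\beta$. Hence $[\delta\beta]\in[\HH,\HH]$.
\end{proof}

\section{Commutator subgroups of Hamiltonian groups}

\subsection{The abelianization}

\begin{theorem}\label{thm:main}
Let $(M,\pi)$ be a Poisson manifold. The commutator subgroup of $\tHam_c(M,\pi)$ is the kernel of the surjective homomorphism $\Cal:\tHam_c(M,\pi)\to\HP^c_0(M,\pi)$.
\end{theorem}
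\begin{proof}
The target is abelian, so $[\HH,\HH]\subset\ker\Cal$. Conversely, by Lemma \ref{lem:calabi} and Propositions \ref{prop:formal} and \ref{prop:flat},
\[
\ker\Cal=\HH_0\subset[\HH,\HH]\,\HH_\infty\subset[\HH,\HH].\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:ham}
The commutator subgroup of $\Ham_c(M,\pi)$ consists of the time-1 flows of the Hamiltonians $H$ with $\int_0^1H_t\,dt\in\delta\,\Omega^1_c(M)$. The abelianization is $\HP^c_0(M,\pi)/\Lambda$. In particular, $\Ham_c(M,\pi)$ is perfect if every compactly supported function is the sum of a compactly supported Casimir function and finitely many brackets.
\end{corollary}
\begin{proof}
The surjection $\HH\to\Ham_c(M,\pi)$ maps the commutator subgroup onto the commutator subgroup, and $\Lambda$ is the image of its kernel under $\Cal$. Casimir functions generate the identity, so their classes lie in $\Lambda$.
\end{proof}

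The same argument applies to every quotient of $\HH$. For instance, let $(\GG,\Omega)$ be a symplectic groupoid over $M$. The group $\Bis_{\mathrm{ex},c}(\GG,\Omega)$ of exact Lagrangian bisections \cite{Xu, RybickiLag, Smilde} is a quotient of $\HH$, via the flows of the functions $\tar^*H_t$. Its commutator subgroup therefore consists of the bisections generated by Hamiltonians with vanishing Calabi invariant.

\subsection{Poisson structures without zeros}
When points can be displaced, the classical arguments of Epstein and Ling \cite{Epstein, Ling} describe the commutator subgroup further (see also \cite{MichalikRybicki}). Together with Corollary \ref{cor:ham}, they give the following.

\begin{corollary}\label{cor:normal}
Suppose that $\pi$ vanishes nowhere. Then the kernel of $\Ham_c(M,\pi)\to\HP_0^c(M,\pi)/\Lambda$ is perfect, and it is the smallest normal subgroup of $\Ham_c(M,\pi)$ without a common fixed point.
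\end{corollary}
\begin{proof}
Let $N$ be a normal subgroup without a common fixed point. Choose an open cover of $M$ such that the union of any two intersecting members is displaced by an element of $N$.

The group $\Ham_c(M,\pi)$ is generated by elements supported in members of the cover. To see this, subdivide time, and write $H=\sum_j\chi_jH$ for a subordinate partition of unity. Let $\varphi_j$ be the flow of $(\chi_1+\dots+\chi_j)H$. Then $\varphi_{j-1}^{-1}\varphi_j$ has Hamiltonian $\varphi_{j-1}^*(\chi_jH)$, which is supported near $\supp\chi_j$.

Two such generators $a,b$ either commute, or are supported in a set displaced by some $n\in N$. In the second case, $[a,b]=[[a,n],b]\in N$. Thus $N$ contains the commutator subgroup.

It remains to show that the second derived subgroup has no common fixed point. Near a point $x$, choose $p,q$ with $\{p,q\}=1$. Every germ at $x$ is the germ of a bracket $\{p,h\}$. So there are $u,v\in\delta\,\Omega^1_c(M)$ with $u=p^2/2$ and $v=q$ near $x$. Their flows lie in the commutator subgroup, by Corollary \ref{cor:ham}. Since $X_{\{u,v\}}(x)=X_p(x)\neq0$, the commutator of these flows moves $x$ for small non-zero times.
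\end{proof}

\subsection{Examples}
We conclude with the computations used in the introduction. Statement (i) is the compactly supported version of the result in \cite{MTM}.

\begin{proposition}\label{prop:examples}\leavevmode
\begin{itemize}[noitemsep, topsep=0.3em]
\item[(i).] If $\pi$ has constant rank $2n>0$, with symplectic foliation $(\FF,\omega)$, then $f\mapsto f\omega^n$ induces an isomorphism $\HP_0^c(M,\pi)\cong H^{2n}_c(\FF)$.
\item[(ii).] Let $\mu$ be an area form on a closed connected surface, and let $\pi=\phi\,\mu^{-1}$, where $\phi$ has a nowhere dense zero set. Then $\delta\,\Omega^1(M)=\{\phi h:\int_Mh\mu=0\}$, and there is an exact sequence
\[
0\to\RR\to\HP^c_0(M,\pi)\to C^\infty(M)/(\phi)\to0.
\]
\item[(iii).] If $\mathfrak g$ is the Lie algebra of a compact Lie group, then $C^\infty_c(\mathfrak g^*)$ is the direct sum of $\delta\,\Omega^1_c(\mathfrak g^*)$ and the compactly supported Casimir functions.
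\end{itemize}
\end{proposition}
\begin{proof}
For (i), we have $(\delta\beta)\,\omega^n=\pm n\,d_\FF(\beta\wedge\omega^{n-1})$. Every compactly supported foliated form of degree $2n-1$ can be written as $\beta\wedge\omega^{n-1}$.

For (ii), we have $\delta\beta=\pm\phi\,d\beta/\mu$, and the exact two-forms are those with integral zero. Multiplication by $\phi$ is injective, which gives the exact sequence.

For (iii), take the group to be connected, and let $\overline f$ be the average of $f$ under the coadjoint action. This is a Casimir function. Let $x_a$ be an orthonormal basis of $\mathfrak g$ for an invariant inner product. Let $f'\in C^\infty_c(\mathfrak g^*)$ be the convolution of $f$ with the Green's function of the Laplacian on the group. Then
\[
f-\overline f=\sum_a\{x_a,\{x_a,f'\}\}\in\delta\,\Omega^1_c(\mathfrak g^*).
\]
Brackets have integral zero over each of the compact symplectic leaves, so the sum is direct.
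\end{proof}

\appendix
\section{A Nash--Moser lemma}\label{app}

The operator $T$ in \eqref{eq:lift} need not be the derivative of a map, so the Nash--Moser theorem cannot be quoted directly. However, the usual iteration (see for instance \cite{SaintRaymond}) does not need this property.

Let $X$ and $Y$ be Fr\'echet spaces with increasing sequences of norms $\|\cdot\|_n$. Assume that $X$ has linear smoothing operators $\Sigma_\lambda$, for $\lambda\ge1$, with
\begin{equation}\label{eq:smoothing}
\|\Sigma_\lambda u\|_{n+k}\le C_{n,k}\lambda^k\|u\|_n,\qquad\|(1-\Sigma_\lambda)u\|_n\le C_{n,k}\lambda^{-k}\|u\|_{n+k}.
\end{equation}
Let $\tau\ge1$, $0<\epsilon\le1$ and $U=\{y\in X:\|y\|_{2\tau}<\epsilon\}$. Let $T:U\times X\to Y$ be continuous and linear in the second variable, and let $R(y)$ be a linear right inverse of $T(y)$. Assume that, for $y,y'\in U$ and for $L=T$ and $L=R$,
\begin{align}
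\|L(y)u\|_n&\le C_n\big(\|u\|_{n+\tau}+\|y\|_{n+\tau}\|u\|_\tau\big),\label{eq:A1}\\
\|(T(y')-T(y))h\|_\tau&\le C\,\|y'-y\|_{2\tau}\|h\|_{2\tau}.\label{eq:A2}
\end{align}

\begin{lemma}\label{lem:NM}
Let $\beta\in Y$, with $\|\beta\|_{23\tau+1}$ sufficiently small. There is a sequence $y_k\in U$, starting at $y_0=0$ and converging in $X$ to a point of $U$, with the following property. Put $h_k=y_{k+1}-y_k$, and define
\[
\beta_0=\beta,\qquad\beta_{k+1}=\beta_k-\int_0^1T(y_k+sh_k)h_k\,ds.
\]
Then $\|\beta_k\|_\tau\to0$.
\end{lemma}
\begin{proof}
Let $\lambda_k=\lambda_0^{(3/2)^k}$, with $\lambda_0\ge2$ to be chosen. The constants below do not depend on $k$ or $\lambda_0$. We define
\[
v_k=R(y_k)\beta_k,\qquad h_k=\Sigma_{\lambda_k}v_k,\qquad e_k=\|\beta_k\|_\tau.
\]
We show by induction that $y_k\in U$ and $e_k\le\lambda_k^{-10\tau}$. This holds for $k=0$ if $\|\beta\|_{23\tau+1}\le\lambda_0^{-10\tau}$. Assume that it holds up to $k$.

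By \eqref{eq:A1} we have $\|v_k\|_0\le Ce_k$, and so
\begin{equation}\label{eq:h}
\|h_k\|_n\le C_n\lambda_k^ne_k.
\end{equation}
In particular, $\sum_{j\le k}\|h_j\|_{2\tau}\le C\sum_j\lambda_j^{-8\tau}\le\epsilon/2$ for large $\lambda_0$. Thus $y_{k+1}\in U$.

Next, put $M_k(n)=\|y_k\|_{n+2\tau}+\|\beta_k\|_{n+\tau}$. By \eqref{eq:A1} and \eqref{eq:smoothing},
\[
\|v_k\|_n\le C_nM_k(n),\qquad\|h_k\|_{n+2\tau}\le C_n\lambda_k^{2\tau}M_k(n).
\]
Since $\|h_k\|_\tau\le1$, another application of \eqref{eq:A1} gives $M_{k+1}(n)\le C_n\lambda_k^{2\tau}M_k(n)$. Now $\lambda_0\cdots\lambda_{k-1}\le\lambda_k^2$, and $C_n^k\le C_n'\lambda_k$. Hence
\[
M_k(n)\le C_n\lambda_k^{4\tau+1}\|\beta\|_{n+\tau}.
\]

Because $T(y_k)v_k=\beta_k$, we can write
\[
\beta_{k+1}=T(y_k)(1-\Sigma_{\lambda_k})v_k-\int_0^1\big(T(y_k+sh_k)-T(y_k)\big)h_k\,ds.
\]
We estimate the first term by \eqref{eq:A1} and \eqref{eq:smoothing}, and the second by \eqref{eq:A2} and \eqref{eq:h}. For every $n\geq2\tau$, this gives
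\begin{equation}\label{eq:e}
e_{k+1}\le C_n\lambda_k^{6\tau+1-n}\|\beta\|_{n+\tau}+C\lambda_k^{4\tau}e_k^2.
\end{equation}
For $n=22\tau+1$, we obtain $e_{k+1}\le C\lambda_k^{-16\tau}$. For large $\lambda_0$, this is at most $\lambda_k^{-15\tau}=\lambda_{k+1}^{-10\tau}$, which completes the induction.

Finally, suppose that $e_k=O(\lambda_k^{-\mu})$ for some $\mu\ge10\tau$. Then \eqref{eq:e}, with $n$ large, gives
\[
e_{k+1}=O(\lambda_k^{4\tau-2\mu})=O\big(\lambda_{k+1}^{-\mu-2\tau/3}\big).
\]
So $e_k=O(\lambda_k^{-\mu})$ for every $\mu$. By \eqref{eq:h}, the series $\sum h_k$ converges in every norm, and its sum has $\|\cdot\|_{2\tau}$-norm at most $\epsilon/2$.
\end{proof}

\end{document}
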